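\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\KK{\mathcal{K}}
\def\LL{\mathcal{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Finitely many types of monotile]{Monotiles with a given number of corners come in finitely many types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider topological discs bounded by $k$ smooth arcs of arbitrary shape, which may also carry coloured matching rules. We prove that those which tile the plane fall into finitely many types, each given by a finite system of equations between angles and sides. Nothing is assumed about the tilings, so the types include all aperiodic monotiles with $k$ corners. It follows that the Domino Problem for one such tile is decidable for every $k$, and that a single algorithm covers all such tiles with no reflex corner. The same problem for $29$ coloured rectangles is known to be undecidable.
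\end{abstract}

\maketitle

\section{Introduction}

The Domino Problem of Hao Wang \cite{Wang} asks for an algorithm to decide whether a given set of prototiles tiles the plane. Robert Berger \cite{Ber} showed that there is none, and found the first aperiodic prototile set on the way. His work raised two questions about a single tile: can it be aperiodic, and can it be undecidable? Socolar and Taylor \cite{ST} found an aperiodic hexagon with rules that reach beyond adjacent tiles. Mampusti and Whittaker \cite{MW}, seeking rules between adjacent tiles only, found one governed by a dendritic growth rule. The first question was then answered by shape alone, with the hat and the spectres of Smith, Myers, Kaplan and Goodman-Strauss \cite{Hat,Spectre}.

The second question is open for a topological disc in the plane, although undecidability has come very close. Stade \cite{Sta} proved it for two polygons, and for one polygon with an arbitrary list of permitted edge contacts. Demaine and Langerman proved it for one polycube \cite{DL3} and for one disconnected polyomino \cite{DL2}, and they name the connected case as the main remaining problem. Positive results restrict either the tilings or the tile quite severely. Tilings by translation \cite{BN,Ken} and isohedral tilings \cite{GS} are classified. Rao's computer search \cite{Rao} completes the finite list of types of unmarked convex tile, and Ch\'eritat and Schenker \cite{CS} have classified the finitely many edge rules on a regular hexagon.

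In this paper, we show that a finite list of types exists for discs with any given number of corners. The sides may have any smooth shape, the boundary may be coloured in any way, and a tile may have any number of neighbours. Fixing the number of corners does not limit how much information a tile holds, since a long side can spell out a program to be read by the short sides of other tiles. Indeed, Jeandel and Rolin \cite{JR} proved the Domino Problem undecidable for $44$ coloured rectangles, and Yang and Zhang \cite{YZ} reduced this number to $29$. We prove that a single tile cannot make use of such a program.

\smallskip

We need some terminology. For $k\geq 2$, a \emph{curvilinear $k$-gon} is a closed topological disc whose boundary consists of $k$ regular $C^1$ arcs, its \emph{sides}. These meet at $k$ \emph{corners}, whose interior angles lie strictly between $0$ and $2\pi$. The boundary is coloured, and changes colour at finitely many points, which we ignore. Colours are integers, and we fix an involution $c\mapsto\bar c$ on them. A \emph{patch} is a finite collection of congruent copies with disjoint interiors, such that $c$ faces $\bar c$ along every shared arc. A \emph{tiling} is an infinite such collection that covers the plane. Using one colour $c=\bar c$ gives tiling by shape alone. Reflected copies may be allowed or forbidden, and we fix either convention. We write $D$ for the diameter of a tile, $L$ for its perimeter, and $\ell$ for the length of its shortest side.

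A \emph{word} is a coloured, oriented, regular $C^1$ arc, possibly empty or self-crossing, taken up to direct isometry. Its length is $|w|$. The product $uv$ joins $v$ to the end of $u$ so that the tangents agree, and $v$ is a \emph{factor} of $uvw$. The \emph{mate} $\bar w$ is $w$ traversed backwards with each colour $c$ replaced by $\bar c$. The \emph{mirror image} $w^*$ is $w$ reflected and traversed backwards. We orient tile boundaries counterclockwise, so that two tiles read a shared arc as a pair of mates.

A \emph{type} is a finite system of equations for a curvilinear $k$-gon with cyclically numbered sides. It may contain homogeneous integer linear equations in the angles and $\pi$, or in the side lengths. It may also contain equations between products of words, where each word is a side or the mirror image of a side, the mate of one of these, or an unknown non-empty word. A tile is \emph{of this type} if the system has a solution. For example, $w_1=\bar w_3$, $w_2=\bar w_4$ is a type of quadrilateral, and all its members tile the plane.

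Our main result is the following.

\begin{Thm}\label{main}
For each $k\geq2$ there are a constant $C_k$ and a finite list of types such that the following are equivalent for every curvilinear $k$-gon $T$.
\begin{enumerate}
\item $T$ tiles the plane.
\item Some patch of copies of $T$ covers a round disc of radius $C_kDL/\ell$.
\item $T$ is of one of the types on the list.
\end{enumerate}
\end{Thm}

The proof is by compactness, and produces neither the list nor the value of $C_k$. For this reason it gives an algorithm for each $k$, but does not settle the Domino Problem for discs with unboundedly many corners.

Here is an outline. We start with a sequence of tiles that have larger and larger patches, and look for one type that contains infinitely many of them and guarantees a tiling. In Section \ref{limits} we pass to a local limit of the patches, in the manner of Benjamini and Schramm \cite{BS}. A tile whose long side is read by many short sides is rare, so it disappears in the limit and leaves an infinite row of short sides with nothing to face. Section \ref{charges} is the heart of the paper. There we show that, because there is only one prototile, such rows can be matched with \emph{each other}. The tool is a family of counting functions, descended from the counting of bumps and dents \cite{Mann} and from the quasimorphisms of Brooks \cite{Bro}. In Section \ref{proof} we capture the matching in finitely many equations and glue the pieces into a tiling. Compactness and positive density were applied to the angles of a pentagon in \cite{Rao}, and that is the closest precedent we know. Section \ref{domino} gives the consequences for the Domino Problem and for Heesch numbers.

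\section{Limits of patches arising from a sequence of monotiles}\label{limits}

In this section we construct the limit and prove that it has few infinite parts. We first record three facts about words. For words over a finite alphabet, the first is Ehrenfeucht's conjecture \cite{AL,Gub}, and we follow Guba's proof by matrices. The third is a form of the theorem of Fine and Wilf \cite{FW}.

Let $\vartheta(s)$ and $c(s)$ be the tangent angle and colour of a word $w$ at arc length $s$. Put
\[
\widehat w(z)=\int_0^{|w|}e^{zs}\big(d\vartheta(s)+i\,c(s)\,ds\big),
\]
where the Stieltjes integral is defined by parts. Let $w$ act on the field of meromorphic functions by the affine map
\begin{equation}\label{affine}
w\cdot f=\widehat w+e^{z|w|}f .
\end{equation}
Then $(uv)\cdot f=u\cdot(v\cdot f)$. The map \eqref{affine} determines $w$, by uniqueness of Laplace transforms. For non-empty $x$, we write $x^\Z$ for the bi-infinite word $\cdots xxx\cdots$.

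\begin{lemma}\label{words}
\begin{enumerate}
\item Every system of equations between products of finitely many unknown words is equivalent to a finite subsystem.
\item Let $x$ be non-empty, and let $\xi$ be the fixed point of its affine map. A word $y$ commutes with $x$ if and only if $y\cdot\xi=\xi$. This holds if and only if $y$ is a prefix of $xxx\cdots$ whose length is a period of $x^\Z$.
\item If $Z$ is a prefix of both $yZ$ and $y'Z$, and $|Z|\geq|y|+|y'|$, then $yy'=y'y$.
\end{enumerate}
\end{lemma}

\begin{proof}
An equation between words amounts to two integer polynomial equations in the coefficients of the maps \eqref{affine}. So (1) follows from Hilbert's basis theorem. The first equivalence in (2) holds for all affine maps, and the second follows from $yx^m=x^my$. For (3), both $yy'Z$ and $y'yZ$ begin with $Z$.
\end{proof}

Next we describe the combinatorics of a patch. Each side in it is a copy of a side of the prototile or of its reflection, and this gives it one of $k$ or $2k$ \emph{labels}. Label $i$ has a word $w_i$, and an angle $\theta_i$ at its final corner. For a finite string of labels $u=i_1\cdots i_m$, put $w(u)=w_{i_1}\cdots w_{i_m}$.

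At an interior point of a patch, the angles of the tiles add up to $2\pi$. Since they are all positive, at most one side can pass through a point where some tile has a corner. Let $s$ be a side ending at $p$, and let $\tau(s)$ be the next side of the same tile. We define another side $\rho(s)$ starting at $p$ by looking at the tile across the final part of $s$. If that tile has a corner at $p$, then $\rho(s)$ is its side that runs back along $s$, and we call the step from $s$ to $\rho(s)$ a \emph{turn}. Otherwise a side of that tile passes through $p$. Then $\rho(s)$ is the side that continues from $s$ along it, and we call the step \emph{straight}.

A \emph{row} is a maximal sequence of sides joined by straight steps, and a \emph{stretch} is a finite sequence of consecutive sides in a row. Away from the boundary of the patch, $\tau$ and $\rho$ are permutations with the following properties.
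\begin{itemize}
\item[\textbf{P1}:] An orbit of $\tau^{-1}\rho$, called a \emph{vertex}, consists of the sides ending at one point. Its angles add up to $\pi$ if it has a straight step, and to $2\pi$ otherwise.
\item[\textbf{P2}:] An orbit of $\rho$ with a turn has exactly two turns. It consists of two rows whose words are mates.
\item[\textbf{P3}:] An orbit of $\rho$ with no turn is a \emph{closed} row. It faces a second closed row, and their words are mates up to a cyclic shift.
\end{itemize}
For each pair of closed rows, we choose two overlapping sides, one from each row, and join them by a \emph{link}.

Until the end of Section \ref{proof}, we fix a sequence of curvilinear $k$-gons $T_n$, and a patch of copies of $T_n$ covering an open round disc of radius $R_n=nD_nL_n/\ell_n$. Call a tile \emph{inner} if it lies in this disc, and let $N_n$ be the number of sides of inner tiles. Comparing areas shows that, for fixed $m$, the number of tiles within distance $mD_n$ of the bounding circle is
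\begin{equation}\label{boundary}
O(N_nD_n/R_n)=O\big(N_n\ell_n/(nL_n)\big).
\end{equation}

Fix a non-principal ultrafilter. A statement holds for \emph{most} $n$ if it holds on a set in the ultrafilter, and all limits in $n$ are taken along the ultrafilter. We identify sequences that agree for most $n$. Thus the angles $\theta_i$ and the lengths $|w_i|$ belong to the ordered field ${}^*\R$ of sequences of reals. Likewise $w(u)$ is a sequence of words, which we call a \emph{limit word}. An element of ${}^*\R$ is \emph{infinitesimal} if its limit is $0$. Two positive elements have the same \emph{scale} if their ratio has a finite non-zero limit.

Choose a side of an inner tile uniformly at random as the \emph{root}. If reflections are allowed, also reflect the patch with probability $1/2$. Consider the sides that can be reached from the root in at most $m$ steps, using $\tau^{\pm1}$, $\rho^{\pm1}$ and links. With their labels and turns, they form one of finitely many patterns. The limits of the probabilities of these patterns define a probability measure $\mu$ on connected rooted structures of the same kind, which we call \emph{rafts}. We write $\E[X;\FF]$ for the integral of $X$ over an event $\FF$. An event is \emph{invariant} if it does not depend on the position of the root.

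By \eqref{boundary}, moving the root by $\tau$, by $\rho$ or across a link preserves $\mu$. Almost surely, each finite part of a raft occurs in the $n$th patch for most $n$, so finite orbits satisfy \textbf{P1} and \textbf{P2}. By the ergodic theorem, almost surely any pattern that occurs along an infinite orbit does so with positive frequency in both directions. An orbit of $\rho$ has at most two turns and one link, so an infinite orbit has neither, and is a bi-infinite row. Hence \textbf{P3} holds for finite orbits as well.

The \emph{scale} of an infinite row is the scale of its longest side. There are only finitely many scales of sides, and we represent each by the length $\sigma$ of the longest side of that scale.

The next proof is a planar version of the trifurcation argument of Burton and Keane \cite{BK}.

\begin{lemma}\label{two}
Almost surely, the number of infinite rows in a raft plus the number of infinite vertices is at most two.
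\end{lemma}

\begin{proof}
Consider the graph on the $N=N_n$ sides of inner tiles whose edges are given by $\tau$, $\rho$ and the links. For each orbit of $\rho$ or $\tau^{-1}\rho$, add a \emph{hub} joined to all its members. This graph is planar. To see this, draw each side as a point just inside its tile, and draw $\tau$ within the tiles. Draw $\rho$ as a thin loop around the slightly shortened curve shared by two rows. Each orbit then bounds a region in which its hub can be placed. Two closed rows bound an annulus, which their link cuts into a disc with room for both hubs.

Suppose the lemma fails. Then there is $\delta>0$ such that, for every $M$ and most $n$, the graph on the sides contains $t\geq\delta N$ disjoint trees of bounded size with the following property. Each tree contains the midpoints of three non-overlapping pieces of orbit, each having $2M+1$ members.

Contract each tree to a point, and keep only the three corresponding edges to hubs. We obtain a plane bipartite multigraph with $3t$ edges and at most $t+2N/M$ nodes. By Euler's formula, applied to each component, the number of edges is at most twice the number of nodes plus the number of two-sided regions. A two-sided region lies between consecutive edges at a hub that come from the same tree, so it accounts for a gap of at least $M$ members of an orbit. There are at most $2N/M$ such gaps. Therefore $3t\leq 2t+6N/M$, which is false for large $M$.
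\end{proof}

\section{Charges and the matching of infinite rows}\label{charges}

The aim of this section is Proposition \ref{closed}. It provides a family of rafts in which every stretch of an infinite row can be covered by another infinite row.

\begin{definition}
A \emph{charge} is a real function $H$ on limit words such that, for some constant $C$,
\[
|H(uv)-H(u)-H(v)|\leq C\qquad\text{and}\qquad H(\bar w)=-H(w).
\]
If reflections are allowed, we also require that $H(w^*)=H(w)$.
\end{definition}

Suppose the root lies in an infinite or closed row. We define the \emph{drift} $\kappa_H$ of that row to be $\lim_m H(w(u_m))/m$, where $u_m$ consists of the first $m$ labels along the row. By the subadditive ergodic theorem, the limit exists almost surely and is the same in both directions. For any other row, $\kappa_H$ is the charge of its word divided by its number of sides. The function $\kappa_H$ is bounded.

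The number $\lim_m H(w^m)/m$ is within $C$ of $H(w)$, and is unchanged by a cyclic shift of $w$. So \textbf{P2} and \textbf{P3} imply that finite rows cancel in pairs. That is, for every invariant event $\FF$,
\begin{equation}\label{finite cancel}
\E[\kappa_H;\FF]=\E[\kappa_H;\FF\text{ and the root lies in an infinite row}].
\end{equation}
If $H$ is additive, meaning that $C=0$, then this also equals $\E[H(\mathrm{root});\FF]$.

Fix a $\Q$-linear map $\Lambda\colon{}^*\R\to\R$ that sends each bounded sequence to its limit. Suppose that functions $H_n$ on ordinary words satisfy the conditions for a charge with a common constant $C$, and that $|H_n(w)|\leq C|w|/\ell_n$. Then $H(w)=\Lambda\big((H_n(w))_n\big)$ is a charge. We call such charges \emph{tame}.

\begin{lemma}\label{balance}
If $H$ is tame, then $\E[\kappa_H]=0$.
\end{lemma}

\begin{proof}
Divide the sides of inner tiles into maximal stretches, and add up the values of $H_n$ on their words. For an entire closed row $w$, use the value $\lim_m H_n(w^m)/m$. The parts of the stretches that face non-inner tiles form arcs, each contained in a side, whose number is bounded by \eqref{boundary}. Each arc has charge at most $CL_n/\ell_n$ in absolute value. Once we cut out these arcs, the remaining pieces cancel in pairs. So the sum is $O(N_n/n)$.

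Write this sum as $N_n(\Phi_n+e_n)$, where $\Phi_n$ is the mean of $H_n$ over the $k$ sides of $T_n$. Then $N_ne_n$ is the sum of the \emph{defects} of the maximal stretches, where the defect of a stretch is its charge minus the charges of its sides.

The defect of a fixed string is bounded in $n$, so its limit is the defect computed with $H$. For a stretch with more than $M^2$ sides, the defect per side is within $O(1/M)$ of its average over windows of $M$ consecutive sides. Under $\mu$, the probability that the root lies in a finite row with at least $M$ sides tends to zero with $M$. Taking the limit in $n$ and then in $M$ gives
\[
\lim e_n=\E[\kappa_H-H(\mathrm{root})].
\]
Since $\Phi_n+e_n\to0$, the sequence $\Phi_n$ is bounded. Its limit is therefore $\Lambda((\Phi_n)_n)$, which equals $\E[H(\mathrm{root})]$ by $\Q$-linearity. Adding the two limits proves the lemma.
\end{proof}

The last step is where we need a monotile. The numbers $H_n(w_i)$ may be unbounded, and we can control their mean only because every side has frequency exactly $1/k$. With two prototiles, a rare one could absorb the charge of a common one.

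Fix a scale $\sigma$. A \emph{pointed row} is the label sequence of an infinite row of scale $\sigma$, together with a base point. Positions along it are real numbers, obtained as limits of distances divided by $\sigma$. Choose the root according to $\mu$, restricted to these rows, and choose the base point by length measure on the root. This defines a finite measure $\nu$ on pointed rows, which is invariant under sliding the base point. Let $\gamma_H(r)$ be the drift of $r$ divided by its mean side length in units of $\sigma$. Then $\int\gamma_H\,d\nu$ is the contribution of the rows of scale $\sigma$ to $\E[\kappa_H]$.

\begin{definition}
A \emph{matching} at scale $\sigma$ is a measure on pairs $(r,r')$ of pointed rows with the following properties. Both marginals are $\nu$. The measure is invariant under sliding the base point forwards in $r$ and equally far backwards in $r'$. Almost surely, the mate of every stretch of either row occurs in the other row at the opposite position.
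\end{definition}

\begin{lemma}\label{matching}
Suppose that, for every charge $H$, the infinite rows of scale larger than $\sigma$ contribute zero to $\E[\kappa_H]$. Then there is a matching at scale $\sigma$.
\end{lemma}

\begin{proof}
Let $U$ range over the countably many limit words $w(u)$ and $\overline{w(u)}$ of length $O(\sigma)$. For a pointed row, let $f_U(t)$ be the distance from position $t$ to the midpoints of the occurrences of $U$, truncated at $1$. Call the family $f=(f_U)_U$ the \emph{trace} of the row. Traces lie in the compact metrisable space of all families of $1$-Lipschitz functions $\R\to[0,1]$. This space has an involution $(\iota f)_U(t)=f_{\bar U}(-t)$. We claim that the distribution of the trace under $\nu$ is $\iota$-invariant.

Let $F$ be a Lipschitz function of finitely many of the values $f_U(t)$, and put $G=F-F\circ\iota$. It suffices to show that $\int G\,d\nu=0$. If reflections are allowed, then $\nu$ is invariant under taking mirror images, so we may assume that $F$ is too. For each $n$, define the trace of an ordinary word at one of its points in the same way, using the $n$th terms of $U$ and $\sigma$. Put
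\[
H_n(w)=\frac1{\sigma_n}\int_0^{|w|}G(\text{trace of $w$ at $s$})\,ds .
\]
The integrand depends only on a window of length $O(\sigma_n)$, so this defines a tame charge $H$. Rows of smaller scale have $\kappa_H=0$, and rows of larger scale contribute zero by hypothesis. Rows of scale $\sigma$ contribute $\int G\,d\nu$, since the integrands are uniformly Lipschitz in $s/\sigma_n$. The claim now follows from Lemma \ref{balance} and \eqref{finite cancel}.

Choose a trace $f$ from its distribution. Then choose $r$ and $r'$ independently from $\nu$, conditioned to have traces $f$ and $\iota f$. The result is a matching.
\end{proof}

One would expect matched rows to have opposite drifts. The only possible exception occurs when they can slide along each other. Call a row of scale $\sigma$ \emph{fine} if all its stretches are factors of $x^\Z$, for some limit word $x$ with $|x|/\sigma$ infinitesimal. By Lemma \ref{words}, applied within one side of scale $\sigma$, a row is fine as soon as each of its stretches has a period that is an infinitesimal multiple of $\sigma$. A fine row is \emph{polar} if $\bar x$ is not a cyclic shift of $x$, nor of $x^*$ when reflections are allowed. This depends only on $x^\Z$, which is determined up to shift by any side of scale $\sigma$ in the row.

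\begin{lemma}\label{opposite}
Fix a matching at scale $\sigma$ and a charge $H$. Then $\gamma_H(r')=-\gamma_H(r)$ for almost every pair in which $r$ is not polar. If $|H(w)|\leq\lim|w|/\sigma$ for all $w$, then this holds for almost every pair.
\end{lemma}

\begin{proof}
A stretch of $r$ is the mate of a stretch of $r'$, apart from words of length $O(\sigma)$ at its ends. This proves the second statement.

Suppose that $r$ is fine and not polar, so that the same is true of $r'$. Let $y$ be the word from the start of one side of scale $\sigma$ to the start of another with the same label. Then $y^\Z$ is a shift of $x^\Z$, so $\bar y$ is a cyclic shift of $y$, or of $y^*$ when reflections are allowed. Hence $\lim_mH(y^m)/m$ equals its own negative, and $|H(y)|\leq C$. Both rows therefore have zero drift.

Now suppose that $r$ is not fine. Then some stretch $U$ has no period that is an infinitesimal multiple of $\sigma$. It follows that $r'$ contains exactly one occurrence of $\bar U$ at the opposite position. The mate of every longer stretch extends this occurrence. So the two rows have a unique exact alignment as mates.

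In this alignment, consider the word between the start of the side of $r$ at position $t$ and the end of the side of $r'$ at position $-t$. Let $b(t)$ be the absolute value of its charge. The word is determined by two finite strings with a marked side in each, and by a choice among finitely many occurrences. So $b(t)$ is a measurable function of the pair, and its distribution does not depend on $t$. The charge of the stretch of $r$ from $0$ to $t$, plus that of the stretch of $r'$ from $-t$ to $0$, is at most $b(0)+b(t)+O(1)$ in absolute value. As $b(t)/t\to0$ in measure, dividing by $t$ proves the lemma.
\end{proof}

For an invariant event $\EE$, let $\LL_\sigma(\EE)$ be the set of strings that occur with positive probability in infinite rows of scale $\sigma$ in rafts belonging to $\EE$.

\begin{prop}\label{closed}
There is an invariant event $\EE$ of positive probability such that
\begin{enumerate}
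\item almost every raft in $\EE$ has only finite vertices, and
\item for every $\sigma$ and $u\in\LL_\sigma(\EE)$, there is $v\in\LL_\sigma(\EE)$ such that $\overline{w(u)}$ is a factor of $w(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose a scale has a matching and almost surely has no polar rows. By Lemma \ref{opposite}, it contributes zero to $\E[\kappa_H]$ for every charge $H$. Working downwards from the largest scale and using Lemma \ref{matching}, we obtain matchings at all scales down to and including the first one with polar rows. There are two cases.

Suppose first that there are almost surely no polar rows. Let $\EE$ consist of all rafts. Every scale has a matching, which gives (2), and $\E[\kappa_H]=0$ for every charge $H$.

To prove (1), note that no non-trivial non-negative rational combination of the infinitesimal angles $\theta_i$ vanishes, and that $\pi$ is not in their rational span. By Farkas' lemma, there is a $\Q$-linear map $\Lambda'\colon{}^*\R\to\R$ that is positive on these angles and has $\Lambda'(\pi)=0$. Let $H(w)$ be $\Lambda'$ applied to the total turning of the tangent along $w$. This is an additive charge, so $\E[H(\mathrm{root})]=0$. Around a tile, the turnings of the sides and the exterior angles $\pi-\theta_i$ add up to $2\pi$. Therefore $\E[\Lambda'(\theta_{\mathrm{root}})]=0$. Finite vertices contribute zero to this expectation, by \textbf{P1}. An angle at an infinite vertex recurs there infinitely often, so it is infinitesimal and contributes positively. Hence infinite vertices have probability zero.

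Now suppose that polar rows have positive probability, and let $\sigma$ be the largest scale at which this happens. Choose $x$ so that polar rows of scale $\sigma$ following $x^\Z$ have positive probability. Let $X$ be the set of cyclic shifts of $x$, together with those of $x^*$ if reflections are allowed. The set $\bar X$ of their mates is disjoint from $X$. Let $H_n(w)$ be the length of the set of points at which a member of $X$ begins in $w$, minus the corresponding length for $\bar X$, all divided by $\sigma_n$. This defines a tame charge $H$, and $H$ is additive because $|x|/\sigma$ is infinitesimal.

By Lemma \ref{balance}, the values of $H$ on the sides of a tile add up to zero. Consequently $\E[\kappa_H;\FF]=0$ for \emph{every} invariant event $\FF$. Let $\EE$ be the event that the raft has an infinite row with $\kappa_H\neq0$. It has positive probability, since the rows following $x^\Z$ have positive drift. Let $\FF$ be the event that the raft has an infinite row of positive drift and none of negative drift. By \eqref{finite cancel} this is null, and the same is true with the signs exchanged. So almost every raft in $\EE$ has an infinite row of each sign. By Lemma \ref{two}, it has no other infinite row and no infinite vertex. This proves (1).

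It also shows that the infinite rows of rafts in $\EE$ are exactly the infinite rows with $\kappa_H\neq0$. Such rows have scale at least $\sigma$. Each of these scales has a matching, which pairs such rows with each other by Lemma \ref{opposite}. This proves (2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Proposition \ref{closed} consists of infinitely many statements, each true for most $n$. In this section we make them all true for a single tile, and then assemble a tiling. For equations, Lemma \ref{words} is enough. Saying that one word is a factor of another involves an unknown offset, however, and we must show that finitely many offsets generate all those that we need.

For a curvilinear $k$-gon $S$, we write $w_S(u)$ for the ordinary word given by a string $u$.

\begin{lemma}\label{transfer}
There is a type $\KK$ such that $T_n$ is of type $\KK$ for most $n$, and every $S$ of type $\KK$ has the following properties.
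\begin{enumerate}
\item Every integer linear relation among the angles and $\pi$, or among the side lengths, that holds for most $T_n$ also holds for $S$. So does every equation $w(u)=\overline{w(v)}$.
\item Let $r$ be a bi-infinite sequence of labels in which every substring recurs infinitely often, and let $\sigma$ be the scale of its longest side. Let $\mathcal V$ be a set of strings with no side of larger scale. Suppose that, for each substring $u$ of $r$, the limit word $\overline{w(u)}$ is a factor of $w(v)$ for some $v\in\mathcal V$. Then the same holds with $w_S$ in place of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first make a finite list of auxiliary limit words. Fix a scale $\sigma$, and let $m$ be the least length of a side of that scale. For labels $i$ and $j$ of scale $\sigma$, a \emph{placement} is an offset at which $\bar w_i$ and $w_j$ overlap in length at least $m/3$ and agree on the overlap. Cover the range of offsets by finitely many closed intervals of length $m/100$. A \emph{class} consists of $i$, $j$ and one of these intervals that contains a placement.

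For each class, choose a factor $Z$ of $\bar w_i$ of length $m/4$ that lies in the overlap for every placement in the class. Write
\[
\bar w_i=PZP'\qquad\text{and}\qquad w_j=QZQ',
\]
using the earliest occurrence of $Z$ in $w_j$ whose offset is in the interval. Any placement in the class puts $Z$ after a prefix $Qy$ of $w_j$, where $|y|\leq m/100$ and $Z$ is a prefix of $yZ$. By Lemma \ref{words}, these words $y$ all commute. So we may choose a non-empty limit word $x$ that commutes with all of them. Do this for all scales and classes.

The coefficients in \eqref{affine} of a limit word lie in the ultrapower of the field of meromorphic functions. Let $K$ be the subfield generated over $\Q$ by the coefficients of the $w_i$, the $\bar w_i$, and all the words $P,Z,P',Q,Q',x$. We claim that the group
\[
\Gamma=\{t\in{}^*\R: e^{zt}\in K\}
\]
is finitely generated. A subfield of a finitely generated field is finitely generated. So the field generated by the $e^{zt}$ with $t\in\Gamma$ is already generated by those with $t$ in some finitely generated subgroup $\Gamma_0$. For $t\in\Gamma$ we can then write $e^{zt}g=f$, where $f$ and $g$ are non-zero rational combinations of exponentials from $\Gamma_0$. Distinct exponentials are linearly independent over $\Q$, so $t\in\Gamma_0$. This proves the claim.

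For each class, the periods of $x^\Z$ that lie in $\Gamma$ form a finitely generated group. Choose finitely many limit words $y_1,y_2,\dots$ that commute with $x$ and whose lengths generate this group. Together with the words $P,Z,P',Q,Q',x$, these make up our list, from which we omit any empty words.

Consider all equations that hold for most $n$ between products of the $w_i$, the $\bar w_i$ and the words on the list. By Lemma \ref{words}, they are equivalent to finitely many of them. Let $\KK$ consist of these finitely many equations, with the listed words as unknowns, together with a basis for the linear relations in (1). Then most $T_n$ are of type $\KK$, and (1) holds.

We now prove (2). Fix a solution of $\KK$ for $S$, and a substring $u_0$ of $r$. Let $\omega$ be the mate of the bi-infinite word that $r$ spells for $S$. We may enlarge $u_0$. So we may assume that it contains a side of scale $\sigma$, and that $F=\overline{w_S(u_0)}$ has the following property for the solution word $x$ of each class: either $F$ is not a factor of $x^\Z$, or every factor of $\omega$ is.

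Let $M$ be large. Choose a substring $u$ of $r$ and mark more sides of scale $\sigma$ in it than there are classes, with $M$ disjoint copies of $u_0$ between any two marks. Take an occurrence of the limit word $\overline{w(u)}$ in $w(v)$, where $v\in\mathcal V$. The sides of $v$ of smaller scale have total length an infinitesimal multiple of $\sigma$. So each marked side overlaps a side of $v$ of scale $\sigma$ in length at least $m/3$, and gives a placement. Two of these placements are in the same class.

We have found factors $\bar w_iA\bar w_i$ of $\overline{w(u)}$ and $w_jBw_j$ of $w(v)$ whose first and last terms are placed in this class. Here $A$ is a product of mates of sides and includes $M$ copies of $\overline{w(u_0)}$, while $B$ is a product of at least $Mm/\sigma-2$ sides. Put $U=ZP'AP$ and $V=ZQ'BQ$. Then
\[
yU=Vy'
\]
for limit words $y$ and $y'$ that commute with $x$. Applying both sides to the fixed point $\xi\in K$ of $x$ gives
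\[
e^{z|y|}(U\cdot\xi-\xi)=V\cdot\xi-\xi .
\]
If $U\cdot\xi=\xi$, then both $U$ and $V$ commute with $x$. Otherwise $|y|\in\Gamma$, and hence $|y'|\in\Gamma$. In that case there are products $Y_1,\dots,Y_4$ of the listed words $y_1,y_2,\dots$ such that $Y_2y=Y_1$ and $y'Y_3=Y_4$. It follows that
\[
Y_1UY_3=Y_2VY_4 .
\]
In either case we have equations that involve only sides, their mates and listed words. They therefore hold for $S$, as do the equations saying that each $Y_a$ commutes with $x$. From now on all words are evaluated for $S$. We conclude that
\[
\cdots xx\,U\,xx\cdots\qquad\text{and}\qquad\cdots xx\,V\,xx\cdots
\]
are shifts of one another.

Suppose $F$ is not a factor of $x^\Z$. The first word contains three disjoint copies of $F$. In the second word none of them fits within a periodic tail, so the middle one lies in $V$. Suppose instead that every factor of $\omega$ is a factor of $x^\Z$. Then the first word consists of three pieces of $x^\Z$, separated by $ZP'$ and $P$. The length of $V$ grows with $M$. So for large $M$ it contains a long piece of $x^\Z$, and hence contains $F$. Since $V$ is a factor of $w_S(v)$, this proves (2).
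\end{proof}

\begin{lemma}\label{assembly}
Every curvilinear $k$-gon $S$ of type $\KK$ tiles the plane.
\end{lemma}

\begin{proof}
Let $\EE$ be the event from Proposition \ref{closed}. After discarding a null set, every raft in $\EE$ has all the almost sure properties above, and every substring of its infinite rows of scale $\sigma$ lies in $\LL_\sigma(\EE)$.

Given such a raft, take one copy of $S$ for each orbit of $\tau$, reflected if its labels require this. By Lemma \ref{transfer}(1), we can glue together each pair of rows as in \textbf{P2}. For a pair of closed rows with strings $u$ and $v$, apply Lemma \ref{transfer}(2) to the periodic sequence $\cdots uuu\cdots$ and the powers of $v$. We find that $\overline{w_S(u)}$ is a factor of a power of $w_S(v)$. It has the same length as $w_S(v)$, so it is a cyclic shift of $w_S(v)$, and these rows can be glued too.

All vertices are finite, and satisfy \textbf{P1} for the angles of $S$. So the result is a flat surface with no cone points. Its boundary curves are the infinite rows.

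Call these surfaces, and all their pointed limits, \emph{$S$-surfaces}. Every sequence of pointed $S$-surfaces has a convergent subsequence. Indeed, a side of $S$ overlaps at most $L/\ell+2$ others, and a bounded number of corners meet at a point. So near the base point there are finitely many gluing patterns, each described by finitely many bounded offsets. The condition that glued arcs are mates is closed. In a limit, each row is still either glued to another along its whole length or is a bi-infinite boundary curve, and each substring of a boundary curve lies in some $\LL_\sigma(\EE)$.

By Proposition \ref{closed} and Lemma \ref{transfer}(2), the mate of any finite part of a boundary curve occurs in the boundary of an $S$-surface. Taking a limit, we find an $S$-surface with a boundary curve that is the mate of the entire curve. Now start with any $S$-surface, and glue a new one in this way to each of its boundary curves. Do the same for the boundary curves that remain, and repeat. The union is a connected flat surface $\Sigma$ without boundary, tiled by copies of $S$.

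It remains to check that $\Sigma$ is complete. The boundaries of the tiles form a graph of bounded degree, whose nodes are the corners. An edge at the end of a row has length at least $\ell$, since both rows have a corner there. Among three consecutive nodes along a pair of glued rows, two are corners of the same row, and so are at least $\ell$ apart along it. At most one pair of glued rows passes through any node. Hence no two edges shorter than $\ell/2$ are adjacent, and bounded sets in the path metric of the graph are relatively compact.

Since $S$ is piecewise $C^1$ and has no cusps, there is a constant $c$ such that any two points of its boundary at distance $d$ are joined by a boundary arc of length at most $cd$. So a path in $\Sigma$ between points of the graph can be replaced by a path in the graph that is at most $c$ times as long. Bounded subsets of $\Sigma$ therefore meet finitely many tiles, and $\Sigma$ is complete. Its universal cover is the Euclidean plane, and the tiles lift to a tiling by $S$.
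\end{proof}

The theorem now follows by a diagonal argument.

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many types. Let $\KK_1,\KK_2,\dots$ be those whose members all tile the plane. Suppose that, for every $n$, some curvilinear $k$-gon $T_n$ has a patch covering a disc of radius $nD_nL_n/\ell_n$ and is of none of the types $\KK_1,\dots,\KK_n$. By Lemmas \ref{transfer} and \ref{assembly}, there is a $j$ such that most $T_n$ are of type $\KK_j$. Taking such an $n$ with $n\geq j$ gives a contradiction.

So for some $n$, statement (2) with $C_k=n$ implies statement (3) with the list $\KK_1,\dots,\KK_n$. Statement (3) implies (1) by the choice of these types, and (1) clearly implies (2).
\end{proof}

\section{The Domino Problem for a monotile}\label{domino}

We finish by returning to Wang's question. As input to an algorithm, we take a curvilinear polygon whose sides and coloured arcs are semialgebraic sets defined over the real algebraic numbers. This includes polygons, tiles bounded by circular arcs, and tiles bounded by splines. A corner is \emph{reflex} if its angle exceeds $\pi$. The \emph{Heesch number} of a tile that does not tile the plane is the largest number of layers of copies by which it can be surrounded \cite{Mann}.

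\begin{thm}\label{decidable}
\begin{enumerate}
\item For each $k$, there is an algorithm that decides whether a curvilinear $k$-gon tiles the plane.
\item For each $r\geq0$, there is an algorithm that decides this for all curvilinear polygons with at most $r$ reflex corners. In particular, the Domino Problem is decidable for one convex polygon with arbitrarily coloured boundary.
\item A curvilinear $k$-gon of area $A$ that does not tile the plane has Heesch number at most
\[
\pi(C_k+1)^2\,\frac{D^2}{A}\Big(\frac{L}{\ell}\Big)^2,
\]
whatever its colouring.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), compute a rational number $R\geq C_kDL/\ell$. At most $\pi(R+D)^2/A$ tiles of a patch can meet a disc of radius $R$, and we can compute an upper bound for this number. So the existence of a patch covering the disc is a first-order sentence over the real field. This is decidable by Tarski's theorem \cite{Tar}, and Theorem \ref{main} says that it is equivalent to the existence of a tiling.

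For (2), suppose that a tile with $r$ reflex corners and $q$ corners of angle less than $\pi$ tiles the plane. In a patch of $N$ tiles, consider the points where at least three tiles meet. The incidence graph of these points and the tiles is planar and bipartite, so it has at most $6N$ edges. Away from the boundary of the patch, every other corner of angle less than $\pi$ faces a reflex corner. Counting in large discs gives $q\leq r+6$. So we may reject any tile with more than $2r+6$ corners of angle other than $\pi$. For the remaining tiles, we delete or insert corners of angle $\pi$ and apply (1) with $k=2r+6$.

For (3), put $R=C_kDL/\ell$. By Theorem \ref{main}, a patch formed by layers around a central tile leaves uncovered some point within distance $R$ of a given point of that tile. The segment joining the two points meets a tile from every layer. These tiles lie in a disc of radius $R+D$, and comparing areas gives the bound.
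\end{proof}

By \cite{JR,YZ}, nothing like Theorem \ref{decidable} holds for a sufficiently large fixed number of prototiles, even when $k=4$. Our matching rules are those given by shapes and colours. The theorem says nothing about arbitrary lists of permitted contacts as in \cite{Sta}, or about the dendrite rule of \cite{MW}.

What remains of the Domino Problem for one piecewise smooth disc is the dependence on $k$. A computable upper bound for $C_k$ would make the whole problem decidable, including the case of a connected polyomino. In the other direction, any proof of undecidability must use tiles with unboundedly many reflex corners, however intricately their sides are curved or coloured.

\end{document}
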